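\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\fq{{\mathbb F}}
\def\GG{{\mathcal G}}
\def\II{{\mathcal I}}
\def\m{{\mathfrak m}}
\def\dd{{\mathfrak d}}
\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}
\def\rd{{\rm rd}}

\newtheorem*{theoA}{Theorem A}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title{Wild towers of small root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite tower of totally complex number fields of root discriminant less than $65.2$, and one of totally real fields of root discriminant less than $557.5$. The previous records, due to Hajir, Maire and Ramakrishna, were $78.427$ and $857.567$. Infinitely many primes split completely in both towers, and we bound their counting function from below. The towers are wildly ramified at $2$. We prove that they are infinite by a criterion of Golod--Shafarevich type that involves only the Hilbert series of the prescribed local Galois groups.
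\end{abstract}

\maketitle

For a number field $F$, let $\rd_F=|{\rm Disc}(F)|^{1/[F:\Q]}$ be its root discriminant. The two \emph{Martinet constants} are the lower limits of $\rd_F$ as $F$ runs through the totally complex fields and through the totally real fields. Under the GRH they are at least $8\pi e^{\gamma}\approx 44.763$ and $8\pi e^{\gamma+\pi/2}\approx 215.33$; see \cite{Odlyzko}.

Upper bounds come from infinite pro-$2$ towers. Those of Martinet \cite{Martinet} were improved by Hajir and Maire \cite{HM}, by Martin \cite{Martin}, and then by Hajir, Maire and Ramakrishna \cite{HMR}, who reached $78.427$ and $857.567$ by cutting tame towers. To our knowledge these are still the best bounds (for pro-$p$ towers with $p$ odd, see \cite{LX}). The paper \cite{HMR} also answers a question of Ihara \cite{Ihara}: infinitely many primes can split completely in an infinite extension of bounded root discriminant. See also \cite{HamzaMaire}.

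We strengthen both results.

\begin{theoA}
Let $K_1$ be the cubic subfield of $\Q(\zeta_{31})$ and let $K_2=\Q(\sqrt{97})$. There are infinite Galois pro-$2$ extensions $L_1/K_1$ and $L_2/K_2$ with the following properties.
\begin{enumerate}
\item[$(i)$] One has $\sqrt{-1}\in L_1$, and every number field $F\subset L_1$ satisfies
$$\rd_F\leq 31^{2/3}\cdot 2^{523/192}<65.2.$$
\item[$(ii)$] The field $L_2$ is totally real, and every number field $F\subset L_2$ satisfies
$$\rd_F\leq 97^{1/2}\cdot 3^{3/4}\cdot 11^{1/2}\cdot 2^{1487/512}<557.5.$$
\item[$(iii)$] For some $c>0$ and all large $x$, each $L_j$ has at least $(\log\log x)^c$ completely split rational primes $\ell\leq x$. Under the GRH it has at least $(\log x)^c$.
\end{enumerate}
\end{theoA}

On the logarithmic scale used in \cite{HMR}, this removes about $33\%$ and $31\%$ of the distance to the GRH bounds. In each signature, that is more than the sum of the gains made since \cite{Martinet}. We do not determine the Martinet constants.

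The proof has two ingredients. The first is Theorem \ref{theo:criterion}. For $v$ in a finite set $S$ of places of a number field $K$, containing the infinite ones, prescribe a pro-$2$ extension $E_v/K_v$, and let $H_v(t)$ be the Hilbert series of its Galois group. If
$$1-t^2+\sum_{v\in S}\Big(t-1+\frac1{H_v(t)}\Big)\leq 0\quad\text{for some } t\in\,]0,1[,$$
then $K$ has an infinite pro-$2$ extension, unramified outside $S$, whose completions at $v\in S$ lie in $E_v$. No class group or unit group has to be computed, and the local groups need not embed in the global one. The second ingredient is a supply of extensions of $\Q_2$ with large Hilbert series and small different (Proposition \ref{prop:local}). The remaining numerical checks can be done by hand.

Wild ramification of bounded depth was studied by Hajir and Maire \cite{HMwild}. Wild towers are cut in \cite{HMR} by making the decomposition groups abelian, whereas ours are not abelian. Cutting by deep Frobenius elements and by powers of tame inertia is taken from \cite{HMR}. Towers with local conditions have also been used for the unit distance problem \cite{Sawin}. As we recall it, Golod--Shafarevich functions containing Hilbert series of particular finite local groups occur in work of Naslund on that problem. We have not been able to consult that work, and nothing below depends on it.

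\medskip

{\bf Notations.}

$-$ $p$ is a prime, and dimensions are over $\fq_p$. The contragredient of a module $V$ is $V^\vee$.

$-$ $h^i(G,V)=\dim H^i(G,V)$, and $z(G,V)$ is the dimension of the space $Z^1(G,V)$ of continuous cocycles. Thus $h^1-h^0=z-\dim V$.

$-$ For a number field $K$, put $\delta=1$ if $\mu_p\subset K$ and $\delta=0$ otherwise.

$-$ For a sequence $(x_n)$ and a given $t\in\,]0,1[$, put $[x_n]=(1-t)\sum_{n\geq1}x_nt^n$.

\section{Local Hilbert series and the Golod--Shafarevich inequality}

\subsection{The Zassenhaus filtration}

Let $G$ be a finitely generated pro-$p$ group and $I$ the augmentation ideal of $\fq_p[[G]]$. The Zassenhaus filtration is $G_n=\{g: g-1\in I^n\}$; it is compatible with quotients. The theorem of Jennings (\cite{Jennings}, \cite[Chapters 11 and 12]{DDMS}) states that
\begin{equation}\label{eq:jennings}
H_G(t):=\sum_{n\geq0}\dim(I^n/I^{n+1})\,t^n=\prod_{n\geq1}\big(1+t^n+\cdots+t^{(p-1)n}\big)^{\dim G_n/G_{n+1}}.
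\end{equation}
For $t\in\,]0,1[$, the value $H_G(t)\in[1,\infty]$ is the supremum of the values for the finite quotients of $G$. We put $1/\infty=0$.

For a finite $\fq_p[[G]]$-module $V$, one has $Z^1(G,V)=\Hom_G(I,V)$, where a cocycle $c$ corresponds to $g-1\mapsto c(g)$. Hence
\begin{equation}\label{eq:depth}
c(G_m)\subset I^{m-1}V.
\end{equation}

\subsection{Two lemmas}\label{section:lemmas}

In this subsection $G$ is a finite $p$-group. Put $A=\fq_p[G]$, $H=H_G(t)$, and let $N$ be the degree of the polynomial $H_G$. For $n\geq 1$, set
$$V_n=(A/I^n)^\vee\subset A^\vee,\qquad a_n=\dim V_n,\qquad s_n=h^0(G,A/I^n).$$
For $n\leq 0$, set $V_n=0$ and $a_n=0$. Then $IV_n\subset V_{n-1}$, and $[a_{n+1-m}]=t^mH$ for all $m\geq1$.

\begin{lemm}\label{lemm:global}
One has $[z(G,V_n)]=H-1$ and $[s_n]=t(1-t)H+t^{N+2}$.
\end{lemm}

\begin{proof}
The space $\Hom_G(I,V_n)$ is dual to the space of coinvariants $(I\otimes A/I^n)_G\simeq I/I^{n+1}$. This gives the first formula.

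The right annihilator of $I^j$ is its orthogonal for the nondegenerate form that sends $(a,b)$ to the coefficient of $1$ in $ab$. So it has dimension $a_j$. For $j\leq N+1$ it contains $I^{N+1-j}$, which also has dimension $a_j$ because $H_G$ is palindromic by \eqref{eq:jennings}. The two are therefore equal. Now if $n\leq N+1$ and $Ia\subset I^n$, then $I^{N+2-n}a=0$, so $a\in I^{n-1}$. Thus $s_n=\dim I^{n-1}/I^n$ for $n\leq N+1$, while $s_n=1$ for $n\geq N+2$.
\end{proof}

The next lemma is what makes the criterion local. The homomorphism in it is arbitrary.

\begin{lemm}\label{lemm:local}
Let $D\to G$ be a continuous homomorphism from a finitely generated pro-$p$ group. Then for $t\in\,]0,1[$,
$$[z(D,V_n)]\geq H\cdot\Big(1-\frac1{H_D(t)}\Big).$$
\end{lemm}

\begin{proof}
Inflation is injective on cocycles, so we may assume that $D$ is finite. Let $B=\fq_p[D]$, with augmentation ideal $J$. Let $D$ act diagonally on $M=J\otimes_{\fq_p}A$, and filter $M=M^1$ by
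$$M^n=\sum_{i\geq1,\ j\geq 0,\ i+j=n}J^i\otimes I^j.$$
Then $[\dim M/M^{n+1}]=(H_D(t)-1)H$. The identity
$$(g-1)(u\otimes a)=(g-1)u\otimes ga+u\otimes(g-1)a$$
shows that $JM^n\subset M^{n+1}$.

Let $C=M/JM$, and let $C^n$ be the image of $M^n$. In $C$ one has $(g-1)u\otimes a=u\otimes(g^{-1}-1)a$ for $u\in J$. So $C^{n+1}$ is the image of $J\otimes I^n$, and $C/C^{n+1}=(J\otimes A/I^n)_D$. This is the dual of $\Hom_D(J,V_n)$, whence $\dim C/C^{n+1}=z(D,V_n)$.

Choose a basis of $C$ adapted to its filtration, of degrees $n_\alpha$, and lift it to elements $m_\alpha\in M^{n_\alpha}$. Then $\sum_\alpha t^{n_\alpha}=[z(D,V_n)]$. By Nakayama's lemma the $m_\alpha$ generate the $B$-module $M$. Since $J^km_\alpha\subset M^{n_\alpha+k}$, we get
$$\dim M/M^{n+1}\leq\sum_{n_\alpha\leq n}\dim B/J^{n+1-n_\alpha}.$$
Applying $[\,\cdot\,]$ gives $(H_D(t)-1)H\leq H_D(t)\,[z(D,V_n)]$.
\end{proof}

\subsection{The criterion}\label{section:criterion}

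Let $K$ be a number field and $S$ a finite set of places containing all the infinite places. For $v\in S$, let $E_v/K_v$ be a Galois pro-$p$ extension, with group $D_v$. Let $K_E$ be the maximal pro-$p$ extension of $K$ that is unramified outside $S$ and whose localization at each $v\in S$ is contained in $E_v$. The groups $D_v$ and $\Gamma=\Gal(K_E/K)$ are finitely generated, by class field theory. Put
$$P_E(t)=(1-t)(1+\delta t)+\sum_{v\in S}\Big(t-1+\frac1{H_{D_v}(t)}\Big).$$

\begin{theo}\label{theo:criterion}
Let $(g_i)$ be a countable, possibly empty, family with $g_i\in\Gamma_{m_i}$. Suppose that $P_E(t)+\sum_it^{m_i}\leq0$ for some $t\in\,]0,1[$. Then the quotient $G$ of $\Gamma$ by the closed normal subgroup generated by the $g_i$ is infinite.
\end{theo}

We use the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}. Let $V$ be a finite Galois module over $K$ killed by $p$, and let $V'=\Hom(V,\mu_p)$. Let $\mathcal L_v\subset H^1(K_v,V)$ be subgroups, equal to the unramified subgroup for almost all $v$. Then the Selmer group and the dual Selmer group satisfy
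$$\dim H^1_{\mathcal L}(K,V)-\dim H^1_{\mathcal L^\perp}(K,V')=h^0(K,V)-h^0(K,V')+\sum_v\big(\dim\mathcal L_v-h^0(K_v,V)\big).$$
The sum is over all places, with the ordinary $H^0$ at the infinite ones. A finite place with the unramified condition contributes $0$.

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
Suppose that $G$ is finite, and take the notations of \S\ref{section:lemmas}. For $V=V_n$, let $\mathcal L_v=H^1(D_v,V_n)$ if $v\in S$, and let $\mathcal L_v$ be the unramified subgroup otherwise.

A cocycle $c$ representing a Selmer class vanishes on the inertia groups outside $S$ and on $\Gal(\overline K_v/E_v)$ for $v\in S$, since these groups act trivially on $V_n$. So the homomorphism $g\mapsto(c(g),g)$ to the $p$-group $V_n\rtimes G$ factors through $\Gamma$. It follows that $H^1_{\mathcal L}(K,V_n)=H^1(\Gamma,V_n)$.

All composition factors of $V_n'=(A/I^n)\otimes\mu_p$ are isomorphic to $\mu_p$, so $h^0(K,V_n')=\delta s_n$. Dropping the dual Selmer group, we obtain
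\begin{equation}\label{eq:GW}
z(\Gamma,V_n)-a_n+\delta s_n\geq\sum_{v\in S}\big(z(D_v,V_n)-a_n\big).
\end{equation}

By the same argument with $V_n\rtimes G$, a cocycle $c\in Z^1(\Gamma,V_n)$ comes from $G$ as soon as $c(g_i)=0$ for all $i$. By \eqref{eq:depth}, $c(g_i)\in V_{n+1-m_i}$. Hence
$$z(\Gamma,V_n)\leq z(G,V_n)+\sum_ia_{n+1-m_i}.$$
Insert this in \eqref{eq:GW} and apply $[\,\cdot\,]$. Lemmas \ref{lemm:global} and \ref{lemm:local} give
$$H-1+H\sum_it^{m_i}-tH+\delta t(1-t)H+\delta t^{N+2}\geq H\sum_{v\in S}\Big(1-\frac1{H_{D_v}(t)}-t\Big).$$
That is, $H\cdot\big(P_E(t)+\sum_it^{m_i}\big)\geq1-\delta t^{N+2}>0$, contrary to the hypothesis.
\end{proof}

\subsection{Root discriminants}

Let $E$ be a Galois extension of a nonarchimedean local field $k$. Let $\Delta^u$ be its ramification groups in the upper numbering, so that $\Delta^u$ is the inertia group for $-1<u\leq0$. Put
\begin{equation}\label{eq:different}
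\dd(E)=\int_{-1}^\infty\Big(1-\frac1{|\Delta^u|}\Big)\,du.
\end{equation}
By \cite[Chapter IV]{SerreCL}, this is the supremum of the valuations of the differents of the finite subextensions of $E/k$, the valuation being normalized on $k$. Hence every number field $F\subset K_E$ satisfies
\begin{equation}\label{eq:rd}
\rd_F\leq\rd_K\prod_{v\in S,\ v\nmid\infty}{\rm N}(v)^{\dd(E_v)/[K:\Q]}.
\end{equation}

\section{Ihara's question: counting the split primes}

Case $(b)$ below contains the situation of \cite[\S2.3]{HMR}, where the set of split primes is shown to be infinite.

\begin{theo}\label{theo:split}
Let $\tilde K/K$ be one of the following:
\begin{enumerate}
\item[$(a)$] an extension $K_E/K$ with all $\dd(E_v)$ finite and $P_E(t_0)<0$ for some $t_0\in\,]0,1[$;
\item[$(b)$] the maximal pro-$p$ extension unramified outside a finite set $S$ of places prime to $p$, when the generator and relation ranks of its Galois group satisfy $r<d^2/4$, $d\geq 2$.
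\end{enumerate}
Then there are an infinite Galois subextension $L/K$ and a constant $c>0$ such that, for large $x$, at least $(\log\log x)^c$ rational primes $\ell\leq x$ split completely in $L$. Under the GRH, at least $(\log x)^c$ do. Moreover $L$ contains the maximal elementary abelian subextension of $\tilde K/K$.
\end{theo}

We need the following weak form of the effective Chebotarev theorem. There is an absolute constant $c_0$ such that, for $F/\Q$ Galois of degree $n>1$, at least $\sqrt x$ primes $\ell\leq x$ split completely in $F$ whenever $x\geq(|{\rm Disc}(F)|\,n^n)^{c_0}$; see \cite[Theorem 3.1]{TZ}. Under the GRH it suffices that $x\geq(2\log|{\rm Disc}(F)|)^{c_0}$; see \cite[Th\'eor\`eme 4]{SerreCheb}.

\begin{proof}
Put $\Gamma=\Gal(\tilde K/K)$, $d=\dim\Gamma/\Gamma_2$ and $k=[K:\Q]$. There are $t_0\in\,]0,1[$ and $\varepsilon>0$ such that $\Gamma$ remains infinite when cut by elements $g_i\in\Gamma_{m_i}$ with $m_i\geq 2$ and $\sum t_0^{m_i}<\varepsilon$. In case $(a)$ this is Theorem \ref{theo:criterion}. In case $(b)$ it is Vinberg's form of the Golod--Shafarevich inequality; see \cite[\S1]{HMR}. Fix $1<\rho<1/t_0$, and choose $m_0\geq2$ with $k\sum_{m\geq m_0}\lceil\rho^m\rceil t_0^m<\varepsilon$.

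Let $F_m$ be the Galois closure over $\Q$ of the fixed field of $\Gamma_m$. For each $m\geq m_0$, take the $\lceil\rho^m\rceil$ smallest rational primes that split completely in $F_m$ and lie under no place of $S$. Each has $k$ places above it in $K$, with Frobenius elements in $\Gamma_m$. Cut $\Gamma$ by one Frobenius element for each of these places, for all $m$. The resulting extension $L/K$ is infinite and contains the fixed field of $\Gamma_2$. All the chosen primes split completely in $L$.

It remains to bound these primes. We have $[\Gamma:\Gamma_m]\leq|\fq_p[[\Gamma]]/I^m|\leq p^{(d+1)^m}$. The field $F_m$ is a compositum of at most $k$ conjugates of a subfield of $\tilde K$. So $\rd_{F_m}$ is bounded and $\log[F_m:\Q]\ll(d+1)^m$. Hence there is $C>\rho$ such that, for large $m$, the primes chosen at step $m$ are at most $x_m=\exp\exp(C^m)$. Put $c=\log\rho/(2\log C)$. For $x_m\leq x<x_{m+1}$, the number of split primes up to $x$ is at least
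$$\rho^m\geq C^{(m+1)c}>(\log\log x)^c.$$
Under the GRH the same argument applies with $x_m=\exp(C^m)$.
\end{proof}

\section{Some wild extensions of $\Q_2$}

From now on $p=2$.

\subsection{Set up}\label{section:setup}

Let $\GG$ be the Galois group of the maximal pro-$2$ extension of $\Q_2$; all fields in this section lie in that extension. Let $\II\subset\GG$ be the inertia group. Its fixed field $\Omega$ is the unramified $\Z_2$-extension of $\Q_2$. Let $\Omega_n$ be the fixed field of $\II\cap\GG_{n+1}$.

Let $E$ be a finite extension of $\Omega$ that is Galois over $\Q_2$, with group $D$. The image of $\II\cap\GG_n$ in $D$ is $\Gal(E/\Omega)\cap D_n$, and $H_{\Z_2}(t)=1/(1-t)$. So \eqref{eq:jennings} gives
\begin{equation}\label{eq:h}
H_D(t)=\frac{h_E(t)}{1-t},\qquad h_E(t)=\prod_{n\geq1}(1+t^n)^{c_n},\qquad 2^{c_1+\cdots+c_n}=[E\cap\Omega_n:\Omega].
\end{equation}
We say that $u$ is a \emph{break} of $E$ of multiplicity $\mu$ if $[D^u:D^{u+}]=2^\mu>1$. The upper numbering is compatible with quotients, so multiplicities do not decrease when $E$ is enlarged. We want fields with small breaks and with $E\cap\Omega_n$ large for small $n$.

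We recall the description of quadratic characters given by Kummer theory (see \cite[Chapters I and III]{FV}). Let $F/\Q_2$ be totally ramified of degree $e$, with uniformizer $\pi$. Let $\sigma$ be the Frobenius of $F\Omega/F$, and $T=\sigma-1$. The residue field $\kappa$ of $\Omega$ has no quadratic extension, and $\ker T^n$ is the unique $\sigma$-stable subspace of $\kappa$ of dimension $n$. Put $X=X(F\Omega)=H^1(F\Omega,\fq_2)$, and let $X^j$ be the subgroup of characters of conductor at most $j+1$. Then:
\begin{itemize}
\item $X^0=0$, and $X^{2e-1}$ has index $2$ in $X$;
\item for even $j$ with $0<j<2e$, one has $X^j=X^{j-1}$;
\item for odd $j$ with $0<j<2e$, the Kummer classes of the elements $1+4u\pi^{-j}$ give a $\sigma$-equivariant isomorphism $\kappa\simeq X^j/X^{j-1}$.
\end{itemize}
Suppose that $F\Omega/\Q_2$ is Galois and has no break other than $1$. Its Herbrand function is then $\varphi(j)=1+(j-1)/e$ for $j\geq1$. So if a finite $\GG$-stable subspace $Y\subset X$ cuts out the field $E$, the breaks of $E$ are those of $F\Omega$, together with
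\begin{equation}\label{eq:herbrand}
1+\frac{j-1}e\quad\text{counted } \dim\,(Y\cap X^j)/(Y\cap X^{j-1})\text{ times}\qquad(j\geq1).
\end{equation}

\subsection{Three constructions}

For $n\geq1$, let $A_n/\Omega$ be the extension cut out by the kernel of $T^n$ on $X^1(\Omega)\simeq\kappa$. It is Galois over $\Q_2$, and its only break is $1$, with multiplicity $n$. It is the only such field, because an inertia group with a single positive break is elementary abelian. In particular $A_1=\Omega(\sqrt{-1})$.

\begin{lemm}\label{lemm:A}
One has $A_n\subset\Omega_n$.
\end{lemm}

\begin{proof}
Write $\Gal(A_n/\Q_2)=M\rtimes\Z_2$ with $M\simeq\fq_2^n$. The affine action on $M$ gives a linear representation of dimension $n+1$, on which $M$ acts faithfully. This representation is killed by $I^{n+1}$, so $\GG_{n+1}$ acts trivially on it.
\end{proof}

\begin{lemm}\label{lemm:B}
There are fields $B_1\subset B_2\subset\cdots$, Galois over $\Q_2$, such that $A_n\subset B_n\subset\Omega_n$ and the breaks of $B_n$ are $1$ and $2$, each with multiplicity $n$.
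\end{lemm}

\begin{proof}
Take $F=\Q_2(\sqrt{-1})$, so that $e=2$ and $X=X(A_1)$. Put $\Delta=\Gal(A_1/\Q_2)\simeq\Z_2\times\Z/2$. Then $\Lambda=\fq_2[[\Delta]]\simeq\fq_2[[T]][U]/(U^2)$, with maximal ideal $\m=(T,U)$. The module $W_n=(\Lambda/\m^n)^\vee$ has dimension $2n-1$; we view it as a space of functions on $\Delta$. Restricting a cocycle to $\ker(\GG\to\Delta)$ and evaluating its values at $1\in\Delta$ gives a map
$$H^1(\GG,W_n)\longrightarrow X.$$
Let $X_n$ be its image. The $X_n$ increase with $n$, and by \eqref{eq:depth} the characters in $X_n$ vanish on $\II\cap\GG_{n+1}$.

The restriction of a cocycle is a $\Delta$-equivariant homomorphism, so it vanishes if its evaluation at $1$ does. The kernel of our map is therefore $H^1(\Delta,W_n)$, of dimension
$$\dim\m/\m^{n+1}-\dim W_n+1=2.$$
Let $n\geq 2$. We have $H^1(\GG,W_n)=H^1(\Q_2,W_n)$. Tate's local duality and Euler characteristic formula \cite[(7.2.6), (7.3.1)]{NSW} give
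$$h^1(\GG,W_n)=\dim W_n+h^0(\GG,W_n)+h^0(\GG,\Lambda/\m^n)\geq(2n-1)+1+2,$$
as $\m^{n-1}/\m^n$ is invariant and has dimension $2$. Thus $\dim X_n\geq2n$, and $Y_n=X_n\cap X^3$ has dimension at least $2n-1$. The last bound holds for $n=1$ too: $X_1$ is spanned by the Kummer class of $2$, which lies in $X^3\setminus X^1$ because $\Q_2(\zeta_8)$ has breaks $1$ and $2$.

Since $\Delta$ is abelian, it acts on $W_n$ by $\GG$-endomorphisms, and $\m W_n\subset W_{n-1}$. Hence $X_n$ is $\Delta$-stable and $\m X_n\subset X_{n-1}$, where $X_0=0$. It follows that
$$T^{n-1}(Y_n\cap X^1)\subset X_1\cap X^1=0\qquad\text{and}\qquad T^nY_n=0.$$
As $X^1\simeq X^3/X^1\simeq\kappa$, the space $Y_n\cap X^1$ has dimension at most $n-1$, and the image of $Y_n$ in $X^3/X^1$ has dimension at most $n$. Since $\dim Y_n\geq 2n-1$, both bounds are attained.

Let $B_n/A_1$ be cut out by $Y_n$. It lies in $\Omega_n$, and it has the stated breaks by \eqref{eq:herbrand}. The fixed field of its last ramification group is $A_n$, by the uniqueness of $A_n$.
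\end{proof}

\begin{lemm}\label{lemm:C}
There is a field $C\subset\Omega_4$, Galois over $\Q_2$, which has $3/2$ as a break and is a quadratic extension of $A_a$ for some $a\leq5$.
\end{lemm}

\begin{proof}
Let $F\subset A_2$ be the fixed field of a lift of Frobenius. It is totally ramified of degree $4$, and $F\Omega=A_2$. Let $\chi$ be the character of $F'=F(\sqrt{1+4\pi^{-3}})$ over $F$, and let $C$ be the Galois closure of $F'\Omega$ over $\Q_2$.

The permutation module $W$ on the four embeddings of $F$ is killed by $I^4$. So $\GG_5$ fixes $F$, and by \eqref{eq:depth} every cocycle with values in $W$ vanishes on $\GG_5$. By Shapiro's lemma, $\chi$ is obtained from such a cocycle by restriction and evaluation. Hence the normal subgroup $\GG_5$ fixes $F'$, and $C\subset\Omega_4$.

The image of $\chi$ in $X(A_2)$ lies in $X^3\setminus X^1$. Its conjugates span a space $Y$ of dimension at most $4$, which cuts out $C$. The inertia group of $A_2$ is wild and $\sigma$ fixes $\pi$, so $g\pi\equiv\pi\pmod{\pi^2}$ for all $g\in\GG$. All conjugates of $\chi$ are therefore congruent modulo $X^2=X^1$, and $Y\cap X^1$ has index $2$ in $Y$. By \eqref{eq:herbrand}, the breaks of $C$ are $3/2$, with multiplicity one, and $1$, with multiplicity $a\leq2+3$.
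\end{proof}

\subsection{The local conditions at $2$}

Put $\Pi_n=\Pi_n(t)=(1+t)(1+t^2)\cdots(1+t^n)$.

\begin{prop}\label{prop:local}
For $t\in\,]0,1[$, one has the following values and bounds.
$$\begin{array}{c|c|c}
E&\dd(E)&h_E(t)\geq\\ \hline
A_4B_2&87/32&\Pi_2\Pi_4\\
A_5B_2&175/64&\Pi_2\Pi_5\\
A_6B_3C&1487/512&\Pi_4\Pi_6
\end{array}$$
\end{prop}

\begin{proof}
Let $a\geq b$. The field $A_aB_b$ has degree at most $2^{a+b}$ over $\Omega$, since $[B_b:A_b]=2^b$. Its breaks $1$ and $2$ have multiplicities at least $a$ and $b$. So these are the exact multiplicities, and there is no other break. In the same way $[A_6B_3C:\Omega]\leq2^{10}$, and the breaks of this field are $1$, $3/2$, $2$, with multiplicities $6$, $1$, $3$. Formula \eqref{eq:different} gives
$$\dd(A_aB_2)=2(1-2^{-a-2})+\frac34,\qquad \dd(A_6B_3C)=2(1-2^{-10})+\frac12\cdot\frac{15}{16}+\frac12\cdot\frac78.$$

By Lemmas \ref{lemm:A} and \ref{lemm:B}, $A_aB_b\cap\Omega_n$ contains $A_{\min(a,n)}B_{\min(b,n)}$. By Lemma \ref{lemm:C}, $C$ supplies one further break in the third field when $n\geq4$. So the partial sums $c_1+\cdots+c_n$ of \eqref{eq:h} are at least
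$$(2,4,5,6),\qquad(2,4,5,6,7),\qquad(2,4,6,8,9,10)$$
in the three cases. Since $1+t^n$ decreases with $n$, the bounds for $h_E$ follow.
\end{proof}

\section{New bounds for the Martinet constants}

We now prove Theorem A. By Theorem \ref{theo:split} and \eqref{eq:rd}, it suffices to choose local conditions with the right differents for which $P_E$ takes a negative value. In $P_E(t)/(1-t)$, the global term is $1+t$, and the places of $S$ contribute as follows:
\begin{itemize}
\item a real place with $E_v=\mathbb C$ contributes $t^2/(1-t^2)$;
\item a real place with $E_v=\mathbb R$ contributes $t/(1-t)$;
\item a finite place with $H_{D_v}(t)=h_v(t)/(1-t)$ contributes $1/h_v(t)-1$.
\end{itemize}

\subsection{The totally complex case}

The field $K=K_1$ is totally real, of discriminant $31^2$. As $2$ has order $5$ modulo $31$, it is a cube modulo $31$, so it splits completely in $K$. Let $S$ consist of the three real places, with $E_v=\mathbb C$, and the three places above $2$, with $E_v$ equal to $A_4B_2$, $A_4B_2$ and $A_5B_2$. By Proposition \ref{prop:local},
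$$\frac{P_E(t)}{1-t}\leq\frac2{\Pi_2\Pi_4}+\frac1{\Pi_2\Pi_5}-\Big(2-t-\frac{3t^2}{1-t^2}\Big).$$
At $t=0.37$ one has $\Pi_2\Pi_4>2.5966$ and $\Pi_2\Pi_5>2.6146$. The first two terms then add up to less than $1.1528$, while the bracket exceeds $1.1541$. So $P_E(0.37)<0$.

Let $L_1$ be the extension given by Theorem \ref{theo:split}. Every $E_v$ contains $\sqrt{-1}$, so $K(\sqrt{-1})$ lies in $K_E$, and hence in $L_1$. By \eqref{eq:rd}, the root discriminants in $L_1$ are at most
$$31^{2/3}\cdot2^{\frac13\left(\frac{87}{32}+\frac{87}{32}+\frac{175}{64}\right)}=31^{2/3}\cdot2^{523/192}=65.19\ldots$$

\subsection{The totally real case}

As $97\equiv1\pmod{24}$ and $97\equiv3^2\pmod{11}$, the primes $2$, $3$ and $11$ split in $K=K_2$. Let $S$ consist of the eight places above $\infty$, $2$, $3$ and $11$, with the following conditions.
\begin{itemize}
\item Above $\infty$, take $E_v=\mathbb R$.
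\item Above $2$, take $E_v=A_6B_3C$.
\item Above $3$, adjoin $\sqrt[4]3$ to the unramified $\Z_2$-extension of $\Q_3$. Then $\dd(E_v)=3/4$ and $D_v=\Z/4\rtimes\Z_2$. The dihedral quotient of order $8$ shows that a generator of inertia has depth $1$ and its square has depth $2$. So $h_v=\Pi_2$, as in \eqref{eq:h}.
\item Above $11$, adjoin $\sqrt{11}$ to the unramified $\Z_2$-extension of $\Q_{11}$. Then $\dd(E_v)=1/2$, $D_v=\Z/2\times\Z_2$ and $h_v=\Pi_1$.
\end{itemize}
We obtain
$$\frac{P_E(t)}{1-t}\leq2\Big(\frac1{\Pi_4\Pi_6}+\frac1{\Pi_2}+\frac1{\Pi_1}\Big)-\Big(5-t-\frac{2t}{1-t}\Big).$$
At $t=0.36$ the last bracket equals $3.515$. Also $\Pi_4\Pi_6>2.695$, $\Pi_2=1.536256$ and $\Pi_1=1.36$. So the first term is less than
$$2\,(0.37106+0.65094+0.73530)=3.5146,$$
and $P_E(0.36)<0$.

The extension $L_2$ given by Theorem \ref{theo:split} is totally real. By \eqref{eq:rd}, its root discriminants are at most
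$$97^{1/2}\cdot3^{3/4}\cdot11^{1/2}\cdot2^{1487/512}=557.44\ldots$$
This completes the proof of Theorem A. \qed

\begin{coro}
There are a totally complex number field of root discriminant less than $65.2$, and a totally real one of root discriminant less than $557.5$, whose Hilbert $2$-class field towers are infinite.
\end{coro}

\begin{proof}
In $\Gal(L_j/K_j)$ the nontrivial inertia groups, including the archimedean ones, are finite and form finitely many conjugacy classes. Take the fixed field of an open normal subgroup that meets all of them trivially.
\end{proof}

\subsection{Comments}

Following \cite{HMR}, measure a bound by the logarithm $\partial$ of its ratio to the GRH lower bound. The table gives each bound, with $\partial$ in brackets.

\begin{center}
\begin{tabular}{l|c|c}
&totally complex&totally real\\ \hline
Martinet \cite{Martinet}&$92.368\ (0.724)$&$1058.565\ (1.592)$\\
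Hajir--Maire \cite{HM}&$82.101\ (0.607)$&$954.293\ (1.489)$\\
Martin \cite{Martin}&&$913.493\ (1.445)$\\
Hajir--Maire--Ramakrishna \cite{HMR}&$78.427\ (0.561)$&$857.567\ (1.382)$\\
Theorem A&$65.2\ (0.376)$&$557.5\ (0.951)$
\end{tabular}
\end{center}

We do not claim that our base fields and local conditions are the best ones for Theorem \ref{theo:criterion}. Whether the GRH bounds are sharp remains open.

\end{document}
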